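\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Log}{Log}

\title[Ricci curvature and nilpotency step]{Nonnegative Ricci curvature and the sharp order of the nilpotency step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

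\begin{abstract}
We prove that if the fundamental group of a complete $n$-manifold with $\mathrm{Ric}\ge 0$ contains a torsion-free nilpotent group of rank $k$ and step $s\ge 2$, then $n\ge k+cs^3$, where $c>0$ is a universal constant. Up to the value of $c$, this is optimal for all $k$ and $s$. Nothing is assumed about the escape rate, the diameter growth, or the volume growth. The bounds known before, going back to Milnor's growth estimate, are quadratic in $s$.
\end{abstract}

\maketitle

How far from abelian can the fundamental group of an $n$-manifold with nonnegative Ricci curvature be? By Cheeger and Gromoll, it is virtually abelian if the manifold is closed, or if the sectional curvature is nonnegative \cite{CG_split,CG_soul}. For open manifolds with $\Ric\ge 0$, the finitely generated subgroups of $\pi_1(M)$ are virtually nilpotent \cite{Mil,Gro}, and every finitely generated virtually nilpotent group occurs in some dimension \cite{Wei,Wilk}. What remains is to understand which nilpotent groups occur in a given dimension.

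The classical restriction comes from growth. Let $\Gamma_1=\Gamma$, $\Gamma_{l+1}=[\Gamma,\Gamma_l]$ be the lower central series of a finitely generated subgroup $\Gamma$ of $\pi_1(M)$, and let $d_l$ be the rank of $\Gamma_l/\Gamma_{l+1}$. Milnor's estimate \cite{Mil} and the Bass--Guivarc'h formula \cite{Bass,Gui} give
\begin{equation}\label{eq_milnor}
\sum_{l\ge 1} l\,d_l\le n.
\end{equation}
For a torsion-free nilpotent group of step $s$, this forces $n>s(s+1)/2$. Without further hypotheses, later work improved this bound by an additive constant (see \cite{And} and \cite[Section 1]{NPZ}).

More is known when the geometry at infinity is restricted. Pan introduced the escape rate $E(M,p)\in[0,1/2]$ of minimal geodesic loops. He proved that $\pi_1(M)$ is virtually abelian if $E(M,p)=0$ \cite{Pan_escape}, and then if $E(M,p)\le\epsilon(n)$ \cite{Pan_gap}. When $E(M,p)<1/2$, he showed that the step bounds from below the Hausdorff dimension of an orbit in some asymptotic cone of $\widetilde M$ \cite{Pan_nil}. Building on this, Navarro, Pan, and Zhu \cite{NPZ} proved that
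\begin{equation}\label{eq_NPZ}
n\ge k+4s(s-1)+1
\end{equation}
if $M$ has sublinear diameter growth and $\pi_1(M)$ contains a torsion-free nilpotent group of rank $k=\sum d_l$ and step $s\ge 2$. They asked whether the assumption on diameter growth can be removed.

We show that the correct order is cubic, and that no assumption at infinity is needed.

\begin{thmA}
Let $M$ be a complete $n$-manifold with $\Ric\ge 0$. If $\pi_1(M)$ contains a finitely generated torsion-free nilpotent subgroup of rank $k$ and step $s\ge 2$, then
$$n\ge k+\frac{s^3}{2560}.$$
Conversely, for all $k>s\ge 2$ there is an open manifold with $\Ric\ge 0$, of dimension at most $k+12s^3$, whose fundamental group is torsion-free nilpotent of rank $k$ and step $s$.
\end{thmA}

The new part is the lower bound; the examples are Wei's \cite{Wei}, with the dimension counted. Theorem A answers the question of \cite{NPZ} affirmatively for all $s\ge 10240$ and all $k$. We have not optimized the constants, and for small steps the theorem adds nothing to \eqref{eq_milnor}. In particular, it does not determine the least dimension in which the Heisenberg group occurs.

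Theorem A follows from a family of inequalities that refine \eqref{eq_milnor}. Each $g\in\Gamma$ induces a homomorphism $\ad_g:\Gamma_l/\Gamma_{l+1}\to\Gamma_{l+1}/\Gamma_{l+2}$ by $\gamma\mapsto g\gamma g^{-1}\gamma^{-1}$. We write $d_l(P)$ for the largest rank of a composition
$$\ad_{g_P}\circ\cdots\circ\ad_{g_1}:\Gamma_l/\Gamma_{l+1}\to\Gamma_{l+P}/\Gamma_{l+P+1}.$$

\begin{thm}\label{thm_higher}
Let $M$ be a complete $n$-manifold with $\Ric\ge 0$ and let $\Gamma$ be a finitely generated subgroup of $\pi_1(M)$. Then for all integers $m>P\ge 1$,
$$\sum_{l=m}^{2m-P-1} l\,d_l(P)\le \frac{40\,(n-d_1)}{P}.$$
\end{thm}

In words, the part of the growth that survives $P$ commutators costs about $P$ times as many dimensions as \eqref{eq_milnor} predicts.

\begin{cor}\label{cor_main}
(1) If $M^n$ is open with $\Ric\ge 0$, then $\pi_1(M)$, finitely generated or not, has a nilpotent subgroup of index at most $C(n)$ whose quotient by its torsion has step at most $11\,n^{1/3}$.\\
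(2) The least dimension of a complete manifold with $\Ric\ge 0$ whose fundamental group is the unitriangular group $\mathrm{UT}(\nu,\Z)$ has order $\nu^4$ as $\nu\to\infty$.
\end{cor}

For comparison, the growth degree of $\mathrm{UT}(\nu,\Z)$ has order $\nu^3$.

The proofs in \cite{Pan_gap,Pan_nil,NPZ} study the orbit of the base point in equivariant asymptotic cones. For a general $M$ these orbits can be disconnected and can change type from one scale to the next, as in the examples of Bru\`e, Naber, and Semola \cite{BNS}. We work instead at a typical point $x$ of a ball of large radius $r$, and we look at all the scales $r^{1-u}$ at once. The argument runs as follows:

\smallskip
\noindent the $l$-th layer of $\Gamma$ has about $r^{ld_l}$ elements that move $x$ by at most $r$;\\
$\Rightarrow$ apart from a loss, these are products of powers of much shorter elements, and the loss is paid for by a jump in the dimension of the space near $x$;\\
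$\Rightarrow$ one commutator turns all these products into short elements of the next layer;\\
$\Rightarrow$ after $P$ commutators, very many elements move $x$ by at most $r^{1-u}$, where $u$ is about $P/10$;\\
$\Rightarrow$ a cover of $M$ is strongly collapsed at $x$ on this very small scale.
\smallskip

The last conclusion has to be played against a noncollapsing estimate. We measure collapse by the \textit{volume deficit}
$$D(y,\rho)=\log\frac{\omega_n\rho^n}{\vol B_\rho(y)},$$
where $\omega_n$ is the volume of the unit ball in $\R^n$. Volume comparison gives $D(y,r^{1-u})\le D(p,r)+C(n)$ for $y\in B_r(p)$. On average one gains a factor $4u$.

\begin{thm}\label{thm_collapse}
Let $(Y,p)$ be a complete $n$-manifold with $\Ric\ge 0$, let $\mu_t$ be the heat kernel measure based at $p$, and let $u>0$. Then there is $C=C(Y,p,u)$ such that for all $r\ge 1$,
$$\int_Y D(y,r^{1-u})\,d\mu_{r^2}(y)\le \frac{D(p,r)}{4u}+C.$$
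\end{thm}

The constant $4$ cannot be increased, as $\R\times T^{n-1}$ with $u=1/2$ shows. It is essential for us that it does not depend on $n$.

Several ideas below come from earlier work. The proof of Theorem \ref{thm_collapse} is modeled on Perelman's noncollapsing argument \cite{Per} and uses Ni's entropy formula \cite{Ni}. It involves the Fisher information tensor of a partition of unity; the analogous tensor of the heat kernel is studied in \cite{CK,Ge}. The principle that conjugation by long elements distorts short loops at typical points only boundedly is central to the Margulis lemma of Kapovitch and Wilking \cite{KW}. So is the principle that generators at a new scale force a change of dimension. Sections \ref{sec_conj} and \ref{sec_prog} prove the counting versions that we need, the first by means of an estimate of Colding and Naber \cite{CN}.

Section \ref{sec_pre} collects the results that we quote. Theorem \ref{thm_collapse} is proved in Section \ref{sec_collapse}. Section \ref{sec_conj} treats conjugation, and Section \ref{sec_prog} compares the short elements at two different scales. Section \ref{sec_proof} contains the proofs of Theorem \ref{thm_higher}, Theorem A, and Corollary \ref{cor_main}.

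\tableofcontents

\section{Preliminaries}\label{sec_pre}

All manifolds are connected and complete. As usual, $\Phi(\delta|c_1,...,c_j)$ stands for a nonnegative quantity that tends to $0$ with $\delta$ when $c_1,...,c_j$ are fixed.\\

\noindent\textbf{1.1 Volume and covers}

Under $\Ric\ge0$, the Bishop--Gromov inequality gives, for $\lambda\ge1$,
$$0\le D(y,\rho)\le D(y,\lambda\rho)\le D(y,\rho)+n\log\lambda.$$

A \textit{deck group} of a manifold $X$ is a group acting freely, properly discontinuously, and isometrically on $X$. Let $X^n$ have $\Ric\ge 0$, let $A$ be an abelian deck group, written additively, and let $N=X/A$. For $x\in N$ with a lift $\tilde x\in X$, we put
$$|\gamma|_x=d(\tilde x,\gamma\tilde x),\qquad A_x(\rho)=\{\gamma\in A: |\gamma|_x\le\rho\}.$$
As $A$ is abelian, $|\gamma|_x$ does not depend on the lift. It is symmetric and subadditive in $\gamma$, and $2$-Lipschitz in $x$. The Dirichlet domain at $\tilde x$ shows that $\vol B_\rho(\tilde x)\le \#A_x(2\rho)\vol B_\rho(x)$ and $\#A_x(\rho)\vol B_\rho(x)\le\vol B_{2\rho}(\tilde x)$. Hence
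\begin{equation}\label{eq_count}
\big|\log\#A_x(\rho)-D(x,\rho)+D(\tilde x,\rho)\big|\le C(n).
\end{equation}
In particular, $\#A_x(\lambda\rho)\le C(n)\lambda^n\,\#A_x(\rho)$ for $\lambda\ge 1$.

The next estimate is due to Colding and Naber \cite[Section 3]{CN}. It also follows by iterating \cite[Theorem 1.1]{KL} along the geodesic.

\begin{thm}\label{thm_CN}
Given $n$ and $\delta>0$, there are $r_0,C>0$ with the following property. Let $c:[0,L]\to Y$ be a unit speed minimal geodesic in an $n$-manifold with $\Ric\ge 0$. Then for $t,t'\in[\delta L,(1-\delta)L]$ and $\rho\le r_0L$,
$$\vol B_\rho(c(t))\le C\vol B_\rho(c(t')).$$
\end{thm}

\noindent\textbf{1.2 Heat kernel and entropy}

Let $(Y^n,p)$ have $\Ric\ge 0$. Let $H_t=e^{-f}$ be the heat kernel of $\partial_t-\Delta$ based at $p$, and let $d\mu_t=H_t\,d\vol$. Put
$$S(t)=\int f\,d\mu_t,\qquad J(t)=\int|\nabla f|^2d\mu_t,\qquad \mathcal A=\Hess f-\frac{I}{2t},$$
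where $I$ is the metric tensor. The estimates of Li and Yau \cite{LY} give
\begin{equation}\label{eq_gauss}
H_t\le \frac{C(n)}{\vol B_{\sqrt t}(p)},\qquad \mu_t\big(Y\setminus B_{L\sqrt t}(p)\big)\le\Phi(L^{-1}|n).
\end{equation}
They also give $|S(t)-\log\vol B_{\sqrt t}(p)|\le C(n)$ and $S'=J=\int\Delta f\,d\mu_t\le n/(2t)$; see \cite{Ni}. By Ni's formula \cite{Ni}, the function $tJ+S-\frac n2\log t$ decreases at a rate of at least $2t\int|\mathcal A|^2d\mu_t$. Therefore, for $0<a<b$,
\begin{equation}\label{eq_Ni}
2\int_a^b t\int|\mathcal A|^2d\mu_t\,dt\le D(p,\sqrt b)-D(p,\sqrt a)+C(n).
\end{equation}
We also use the logarithmic Sobolev inequality \cite[Theorem 5.5.2]{BGL}: if $\phi>0$ is smooth and bounded, and $m=\int\phi\,d\mu_1$, then
\begin{equation}\label{eq_LSI}
\int\phi\log\phi\,d\mu_1-m\log m\le\int\frac{|\nabla\phi|^2}{\phi}\,d\mu_1.
\end{equation}

\noindent\textbf{1.3 Ricci limits and splitting maps}

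Let $\mathcal M$ be the pointed measured Gromov--Hausdorff closure of the pointed $n$-manifolds with $\Ric\ge 0$, where measures are normalized on the unit ball. It is compact and metrizable. By Cheeger and Colding \cite[Theorem 2.1 and Proposition 1.35]{CC2}, almost every point of a space in $\mathcal M$ has a unique tangent cone, which is Euclidean; and if a space in $\mathcal M$ is isometric to $\R^\kappa$, then its measure is a multiple of Lebesgue measure.

For a harmonic map $b=(b_1,...,b_\kappa)$ we write
$$e_\rho(b)=\sum_{\alpha,\beta}|\langle\nabla b_\alpha,\nabla b_\beta\rangle-\delta_{\alpha\beta}|+\rho^2\sum_\alpha|\Hess b_\alpha|^2.$$
We use the almost splitting theory of \cite{CC1} in the form recorded in \cite[Section 1 and Lemma 2.1]{KW}.

\begin{thm}\label{thm_split}
Let $(Y_i,y_i)$ be $n$-manifolds with $\Ric\ge 0$ converging to $(Y,y)$.\\
(1) If $Y=\R^\kappa$, then there are harmonic maps $b_i:B_1(y_i)\to\R^\kappa$ with $|\nabla b_i|\le C(n)$ such that the average of $e_1(b_i)$ over $B_1(y_i)$ tends to $0$.\\
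(2) Let $R_i\to\infty$, and let $b_i:B_{R_i}(y_i)\to\R^\kappa$ be harmonic with $b_i(y_i)=0$ and $|\nabla b_i|\le C(n)$. Suppose that for each $R$ the average of $e_1(b_i)$ over $B_R(y_i)$ tends to $0$. Then $Y$ is a metric product $\R^\kappa\times Y'$, and $b_i$ subconverges to the projection onto $\R^\kappa$.
\end{thm}

\noindent\textbf{1.4 Counting in filtered groups}

Let $\Gamma$ be finitely generated. The group $\Gamma_l/\Gamma_{l+1}$ is generated by finitely many commutators $[g_1,[g_2,...,[g_{l-1},g_l]...]]$, and these are multilinear in their entries. Expanding an integer in base $\lceil r\rceil$, one obtains the following standard fact.

\begin{lem}\label{lem_distortion}
For each $v\in\Gamma_l/\Gamma_{l+1}$ there is $C$ such that, for all $r\ge 2$ and all integers $|a|\le r^l$, the class $av$ has a representative of word length at most $Cr$.
\end{lem}

Now let $A=F_0\supseteq F_1\supseteq\cdots\supseteq F_h=0$ be a filtration of an abelian group by subgroups. For $\Sigma\subseteq A$, let $\gr_a\Sigma$ be the image of $\Sigma\cap F_a$ in $F_a/F_{a+1}$.

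\begin{lem}\label{lem_graded}
In the setting of Section 1.1, put $c_a(\rho)=\log\#\gr_aA_x(\rho)$. Then the following hold, with $C=C(n,h)$.\\
(1) $\big|\sum_a c_a(\rho)-\log\#A_x(\rho)\big|\le C$.\\
(2) $0\le c_a(\lambda\rho)-c_a(\rho)\le n\log\lambda+C$ for $\lambda\ge 1$.\\
(3) If $\emptyset\neq\Sigma\subseteq A_x(3n\rho)$, then for any set $\mathcal I$ of indices,
$$\sum_{a\in\mathcal I}\big(c_a(\rho)-\log\#\gr_a(\Sigma-\Sigma)\big)\le\log\#A_x(\rho)-\log\#\Sigma+C.$$
\end{lem}

\begin{proof}
The elements of a finite set $\Sigma$ that lie in one coset of $F_a$ meet at most $\#\gr_a(\Sigma-\Sigma)$ cosets of $F_{a+1}$. Thus
$$\#\Sigma\le\prod_a\#\gr_a(\Sigma-\Sigma).$$
On the other hand, choose representatives in $A_x(\rho)$ for the elements of each $\gr_aA_x(\rho)$. The sums containing one representative for each $a$ are distinct. Therefore
$$\log\#A_x(\rho/2)\le\sum_a c_a(\rho)\le\log\#A_x(h\rho),$$
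which gives (1). Since each $c_a$ is nondecreasing, (2) follows from (1). For (3), each number $c_a(6n\rho)-\log\#\gr_a(\Sigma-\Sigma)$ is nonnegative, and their sum over all $a$ is at most $\log\#A_x(6nh\rho)-\log\#\Sigma$.
\end{proof}

\section{Noncollapsing at very small scales}\label{sec_collapse}

In this section we prove Theorem \ref{thm_collapse}. We take a partition of unity of scale $r^{1-u}$ at time $r^2$ and carry it back to time $1$ along the heat flow, diffusing it just enough for its scale to grow to $1$. The entropy produced by the diffusion absorbs the distortion caused by the transport.

We keep the notation of Section 1.2 and set
$$T=r^2,\qquad \sigma(t)=t^{1-u},\qquad \varepsilon(t)=\frac{u}{1+t^u},\qquad\rho=\sqrt{\sigma(T)}=r^{1-u}.$$
These functions satisfy
\begin{equation}\label{eq_eps}
\frac{\sigma'+\varepsilon}{\sigma}=\frac{1-\varepsilon}{t},\qquad \frac{\sigma}{\varepsilon}=\frac tu\,(1+t^{-u}).
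\end{equation}
To a partition of unity $\{\phi_a\}$ at time $t$ we associate
$$G=\sum_a\frac{d\phi_a\otimes d\phi_a}{\phi_a},\qquad w=\sigma(t)\tr G-\sum_a\phi_a\log\phi_a\ \ge 0.$$

\begin{lem}\label{lem_monotone}
Let $\{\phi_a\}$ be a finite partition of unity at time $T$, consisting of positive smooth functions that are constant outside a compact set. Put $m_a=\int\phi_a\,d\mu_T$. Then
$$\int w\,d\mu_T+S(T)+\sum_a m_a\log m_a-n\log\rho\ \ge\ -\frac{D(p,r)}{4u}-C(Y,p,u).$$
\end{lem}

\begin{proof}
Consider the backward parabolic operator
$$\square=\partial_t+\varepsilon\Delta+(1-\varepsilon)\langle\nabla f,\nabla\,\cdot\,\rangle.$$
We extend each $\phi_a$ to a solution of $\square\phi_a=0$ on $Y\times[1,T]$. If $Y$ is open, we solve on an exhaustion by smooth bounded domains, with the constant boundary values of the data, and pass to a limit. By the maximum principle and interior estimates, the $\phi_a$ are smooth, are bounded below by positive constants, and have sum $1$.

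\textbf{Step 1: a pointwise inequality.} Direct computation and the Bochner formula give
\begin{align*}
\square(\phi_a\log\phi_a)&=\varepsilon\,\frac{|\nabla\phi_a|^2}{\phi_a},\\
\square\frac{|\nabla\phi_a|^2}{\phi_a}&\ge 2\varepsilon\,\phi_a|\Hess\log\phi_a|^2-2(1-\varepsilon)\frac{\Hess f(\nabla\phi_a,\nabla\phi_a)}{\phi_a}.
\end{align*}
Because $\sum\Hess\phi_a=0$, we have $G=-\sum\phi_a\Hess\log\phi_a$. By convexity, $\sum\phi_a|\Hess\log\phi_a|^2\ge|G|^2$. Hence
$$\square w\ge(\sigma'-\varepsilon)\tr G+2\varepsilon\sigma|G|^2-2\sigma(1-\varepsilon)\langle\Hess f,G\rangle.$$
Substitute $G=(I-Q)/(2\sigma)$. The coefficient of $\tr Q$ is then $-(\sigma'+\varepsilon)/(2\sigma)$, so \eqref{eq_eps} yields
\begin{equation}\label{eq_pointwise}
\square w\ge\frac{n\sigma'}{2\sigma}-(1-\varepsilon)\Delta f+\frac{\varepsilon}{2\sigma}|Q|^2+(1-\varepsilon)\langle\mathcal A,Q\rangle.
\end{equation}

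\textbf{Step 2: integration.} For $R>1$, let $\zeta:Y\to[0,1]$ be smooth, equal to $1$ on $B_R(p)$, supported in $B_{2R}(p)$, and such that $|\nabla\zeta|+|\Delta\zeta|\le C(n)/R$ \cite{CC1}. Put $\chi=\zeta^4$. For any smooth $F$, integration by parts gives
\begin{equation}\label{eq_parts}
\frac d{dt}\int\chi F\,d\mu_t=\int\chi\,\square F\,d\mu_t+\int F\big((1+\varepsilon)\langle\nabla\chi,\nabla f\rangle-\varepsilon\Delta\chi\big)d\mu_t.
\end{equation}
In this step, $C'$ denotes constants independent of $R$ and of $t\in[1,T]$. The bracket in the last integral is bounded in absolute value by $C'R^{-1}\zeta^2(1+|\nabla f|)$. Taking $F=\phi_a$ and letting $R\to\infty$, we see that $\int\phi_a\,d\mu_1=m_a$.

Now take $F=w$. Since $0\le w\le C'(1+|Q|)$ and $J\le n/(2t)$, the last integral in \eqref{eq_parts} is at least
$$-\frac1R\int\chi\,\frac{\varepsilon}{2\sigma}|Q|^2d\mu_t-\frac{C'}R.$$
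We insert \eqref{eq_pointwise} and complete the square in $Q$:
$$\frac d{dt}\int\chi w\,d\mu_t\ge\int\chi\Big(\frac{n\sigma'}{2\sigma}-(1-\varepsilon)\Delta f-\frac{\sigma(1-\varepsilon)^2}{2\varepsilon(1-R^{-1})}|\mathcal A|^2\Big)d\mu_t-\frac{C'}R.$$
Integrate over $[1,T]$ and let $R\to\infty$. The right side converges by \eqref{eq_Ni} and dominated convergence. On the left, $w$ is bounded at time $T$ and nonnegative at time $1$. Since $\int_1^T(1-\varepsilon)J\,dt\le S(T)-S(1)$, we obtain
$$\int w\,d\mu_T+S(T)-n\log\rho\ge\int w\,d\mu_1+S(1)-\int_1^T\frac{\sigma(1-\varepsilon)^2}{2\varepsilon}\int|\mathcal A|^2d\mu_t\,dt.$$

\textbf{Step 3: the remaining terms.} Because $\sigma(1)=1$, summing \eqref{eq_LSI} over $a$ gives $\int w\,d\mu_1\ge-\sum m_a\log m_a$. By \eqref{eq_eps},
$$\frac{\sigma(1-\varepsilon)^2}{2\varepsilon}\le\frac{t}{2u}+C(u)\,t^{-u}\cdot t.$$
By \eqref{eq_Ni}, the first summand contributes at most $D(p,r)/(4u)+C(n,u)$. Applying \eqref{eq_Ni} on each interval $[4^j,4^{j+1}]$, we see that the second contributes at most $C(n,u)\sum_j4^{-ju}$, which is finite.
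\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_collapse}]
Let $\{y_a\}$ be a maximal $\rho$-separated subset of $Y$. Choose smooth $\psi_a:Y\to[0,1]$, equal to $1$ on $B_\rho(y_a)$ and supported in $B_{2\rho}(y_a)$, with $|\nabla\psi_a|\le2/\rho$. Put $\phi_a=\psi_a^2/\sum_b\psi_b^2$. At most $C(n)$ of these functions are nonzero at any point, and $\tr G\le C(n)\rho^{-2}$. So $w\le C(n)$ at time $T$.

To apply Lemma \ref{lem_monotone}, merge all but finitely many of the $\phi_a$ into one function, and then take a convex combination with the constant partition, giving the latter a small weight $\eta$. By convexity, neither operation increases $\tr G$. The first does not increase $-\sum\phi_a\log\phi_a$, and the second changes it by an amount that tends uniformly to $0$ with $\eta$. We let $\eta\to0$, drop the nonpositive term $m\log m$ of the merged function, and then exhaust the index set. This gives, for the original partition,
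\begin{equation}\label{eq_almost}
S(T)+\sum_a m_a\log m_a-n\log\rho\ge-\frac{D(p,r)}{4u}-C.
\end{equation}

If $\phi_a(y)>0$, then $m_a\le\mu_T(B_{4\rho}(y))$. Hence
$$\sum_a m_a\log m_a=\int\sum_a\phi_a\log m_a\,d\mu_T\le\int\log\mu_T(B_{4\rho}(y))\,d\mu_T(y).$$
By Jensen's inequality, Fubini's theorem, and volume doubling,
$$\int\log\frac{\mu_T(B_{4\rho}(y))}{H_T(y)\vol B_{4\rho}(y)}\,d\mu_T(y)\le\log\int\frac{\mu_T(B_{4\rho}(y))}{\vol B_{4\rho}(y)}\,d\vol(y)\le n\log2.$$
So the left side of \eqref{eq_almost} is at most $C(n)-\int D(y,\rho)\,d\mu_T(y)$, and the theorem follows.
\end{proof}

\section{Conjugation of short loops}\label{sec_conj}

In this section $X$ is an $n$-manifold with $\Ric\ge0$, $\Gamma$ is a deck group of $X$, $A$ is an abelian normal subgroup, and $N=X/A$. The group $\Gamma$ acts on $N$ through $\Gamma/A$. It acts on $A$ by $\Ad_g\gamma=g\gamma g^{-1}$, and
\begin{equation}\label{eq_conj}
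|\Ad_g\gamma|_x=|\gamma|_{g^{-1}x}.
\end{equation}
Our aim is the following estimate, which holds for all $\gamma$ at once, however short.

\begin{prop}\label{prop_conj}
Given $\eta>0$, there is a positive integer $K=K(n,\eta)$ with the following property. In any ball $B_R(p)\subseteq N$, all points $x$ outside a set of volume at most $\eta\vol B_R(p)$ satisfy
$$|K\Ad_g\gamma|_x\le K^2|\gamma|_x$$
for all $\gamma\in A$ and all $g\in\Gamma$ with $d(p,gp)\le R/2$.
\end{prop}

We first compare lengths along a geodesic.

\begin{lem}\label{lem_along}
Given $\delta>0$, there is a positive integer $K=K(n,\delta)$ with the following property. If $c:[0,L]\to N$ is a unit speed minimal geodesic and $x,y\in c([\delta L,(1-\delta)L])$, then $|K\gamma|_y\le K^2|\gamma|_x$ for all $\gamma\in A$.
\end{lem}

\begin{proof}
Let $\gamma\neq0$ and $a=|\gamma|_x$. Let $r_0$ be given by Theorem \ref{thm_CN} in dimension $n+1$, and let $\Lambda=\Lambda(n,\delta)$ be a large integer to be fixed below. If $\Lambda a>r_0L$, then
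$$|\gamma|_y\le a+2L\le(1+2\Lambda/r_0)\,a.$$

Suppose that $\Lambda a\le r_0L$. The map $(z,t)\mapsto(\gamma z,t+a)$ generates an infinite cyclic deck group of $X\times\R$; call the quotient $Y$. Lift $c$ to $X\times\{0\}$. Both the lift and its image in $Y$ are minimal, because $X\times\R$ and $Y$ project to $N$ by $1$-Lipschitz maps. We apply Theorem \ref{thm_CN} in both manifolds, at radius $\Lambda a$. By \eqref{eq_count}, the numbers
$$\#\{j\in\Z:|j\gamma|_z^2+j^2a^2\le\Lambda^2a^2\},\qquad z=x,y,$$
agree up to a factor $C(n,\delta)$. For $z=x$, all $|j|\le\Lambda/\sqrt2$ are counted. So if $\Lambda$ is large, the number for $z=y$ exceeds $1$. This gives $1\le j\le\Lambda$ with $|j\gamma|_y\le\Lambda a$.

In both cases, any multiple $K$ of $\Lambda!$ with $K\ge1+2\Lambda/r_0$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_conj}]
Write $B=B_R(p)$. For small $\delta>0$, let $K_0=K(n,\delta/2)$ be given by Lemma \ref{lem_along}. We write $x\sim y$ if
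$$|K_0\gamma|_y\le K_0^2|\gamma|_x\quad\text{and}\quad|K_0\gamma|_x\le K_0^2|\gamma|_y\quad\text{for all }\gamma\in A.$$
By \eqref{eq_conj}, this relation is $\Gamma$-invariant.

We claim that most pairs in $B$ are related. The pairs $(z,z')$ such that $z'$ is not a cut point of $z$ form an open set of full measure in $N\times N$. On this set, move $z'$ toward $z$ by the fraction $\delta$ of their distance, and then move $z$ toward the new point in the same way. Each of these two maps is injective, preserves the set, and has Jacobian at least $(1-\delta)^n$ by Bishop's comparison. The resulting points lie at the fractions $\delta(1-\delta)$ and $1-\delta$ of the segment from $z$ to $z'$, so they are related. The composite maps $B_{(1-2\delta)R}(p)\times B_{(1-2\delta)R}(p)$ into $B\times B$. Hence the related pairs fill at least the fraction $(1-\delta)^{2n}(1-2\delta)^{2n}$ of $B\times B$.

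By Markov's inequality, if $\delta=\delta(n,\eta)$ is small, then all $x\in B$ outside a set of volume at most $\eta\vol B$ satisfy
$$\vol\{y\in B:y\not\sim x\}<2^{-n-1}\vol B.$$
Take such an $x$, and let $d(p,gp)\le R/2$. The set $B\cap g^{-1}B$ contains $B_{R/2}(p)$, whose volume is at least $2^{-n}\vol B$. So it contains a point $y$ with $y\sim x$ and $y\sim g^{-1}x$. Then
$$|K_0^2\Ad_g\gamma|_x=|K_0^2\gamma|_{g^{-1}x}\le K_0^2|K_0\gamma|_y\le K_0^4|\gamma|_x,$$
and we take $K=K_0^2$.
\end{proof}

\section{Regular scales and progressions}\label{sec_prog}

We now show that at a typical point, the short elements at one scale are mostly generated by those at a much smaller scale, unless the dimension of the quotient changes in between (Proposition \ref{prop_prog}).

\begin{defn}\label{def_regular}
Let $Y^n$ have $\Ric\ge0$ and let $\eta>0$ be small. A scale $\rho$ is \textit{$\eta$-regular at $y$, of dimension $\kappa$}, if\\
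(1) $d_{GH}((\rho^{-1}Y,y),(\R^\kappa,0))\le\eta$;\\
(2) there is a harmonic map $b:B_{\rho/\eta}(y)\to\R^\kappa$, with $b(y)=0$ and $|\nabla b|\le C(n)$, such that the average of $e_\rho(b)$ over $B_{\rho'}(y)$ is at most $\eta$ for every $\rho'<\rho/\eta$.
\end{defn}

We call $b$ a \textit{splitting map at scale $\rho$}. Condition (2) allows us to apply Theorem \ref{thm_split}(2) to $b$ at every smaller scale as well.

\begin{lem}\label{lem_regular}
The set of $(y,t)\in B_R(p)\times[0,\Lambda]$ such that $e^{-t}R$ is not $\eta$-regular at $y$ has relative measure at most $\Phi(\Lambda^{-1}|n,\eta)$.
\end{lem}

\begin{proof}
For condition (1) we average over scales, as is done for tangent measures (compare \cite{Hoch}). Take any sequence $(Y_i,p_i,R_i)$ and $\Lambda_i\to\infty$. Let $\nu_i$ be the law in $\mathcal M$ of $(e^tR_i^{-1}Y_i,y)$, where $(y,t)$ is uniformly distributed in $B_{R_i}(p_i)\times[0,\Lambda_i]$. Let $\nu$ be a weak subsequential limit. Since $\Lambda_i\to\infty$, the measure $\nu$ is invariant under rescaling.

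For a continuous function $F\ge0$ on $\mathcal M$, let $\bar F(Z,z)$ be the average of $F(Z,z')$ over $z'\in B_1(z)$. This is again continuous. By volume doubling, any function $h\ge 0$ on $Y_i$ satisfies
$$\int_{B_{R_i-\rho}(p_i)}h\le2^n\int_{B_{R_i}(p_i)}\Big(\frac1{\vol B_\rho(y)}\int_{B_\rho(y)}h\Big)d\vol(y).$$
The annulus $B_{R_i}(p_i)\setminus B_{R_i-\rho}(p_i)$ has relative volume at most $n\rho/R_i$. It follows that $\int F\,d\nu\le2^n\int\bar F\,d\nu$. So $\nu$ is absolutely continuous with respect to the law obtained from $\nu$ by moving the base point to a random point of the unit ball. By Section 1.3, $\nu$-almost every $(Z,z)$ therefore has a unique, Euclidean tangent cone at $z$.

Let $\vartheta(Z,z)=\min\{1,\min_\kappa d_{GH}((Z,z),(\R^\kappa,0))\}$. By scale invariance and dominated convergence,
$$\int\vartheta\,d\nu=\lim_{\lambda\to\infty}\int\vartheta(\lambda Z,z)\,d\nu=0.$$
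Thus for each $\eta'>0$, condition (1) with $\eta'$ in place of $\eta$ fails on a set of relative measure at most $\Phi(\Lambda^{-1}|n,\eta')$.

For condition (2), fix $\rho\le\eta R$ and $\eta'\ll\eta$. Let $\Omega\subseteq B_R(p)$ be the set where (1) holds at scale $\rho$ with $\eta'$, and let $\{y_j\}$ be a maximal $(\rho/\eta)$-separated subset of $\Omega$. All points of $\Omega\cap B_{\rho/\eta}(y_j)$ have the same $\kappa$. By Theorem \ref{thm_split}(1), the ball $B_{10\rho/\eta}(y_j)$ carries a harmonic map $b$ to $\R^\kappa$ with $|\nabla b|\le C(n)$ for which $e_\rho(b)$ has average at most $\Phi(\eta'|n,\eta)$. By the weak $(1,1)$ maximal inequality, $b-b(y)$ satisfies (2) at all $y\in B_{\rho/\eta}(y_j)$ outside a set of relative volume $\Phi(\eta'|n,\eta)$. These balls cover $\Omega$, lie in $B_{2R}(p)$, and have overlap at most $C(n)$. Letting $\Lambda\to\infty$ and then $\eta'\to0$ completes the proof.
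\end{proof}

For the rest of this section, $X^n$ has $\Ric\ge0$, $A$ is an abelian deck group, and $N=X/A$. We fix $U>0$ and a sequence $r_i\to\infty$, and we put $\ell_i=\log r_i$.

\begin{defn}\label{def_typical}
Given $x_i\in N$ and $\eta_i\to0$, we call $u\in[0,U]$ \textit{regular} (for the index $i$) if the scale $r_i^{1-u}$ is $\eta_i$-regular both at $x_i$ and at its lifts $\tilde x_i$. The two dimensions are denoted by $\kappa_i(u)$ and $\tilde\kappa_i(u)$. The sequence $x_i$ is \textit{typical} if, for some $\eta_i\to0$, the measure of the set of non-regular $u$ tends to $0$.
\end{defn}

\begin{cor}\label{cor_typical}
For fixed $p\in N$ and $L\ge1$, there are subsets of $B_{Lr_i}(p)$, of relative volume tending to $1$, such that any sequence $x_i$ chosen from them is typical.
\end{cor}

\begin{proof}
Put $R=Lr_i$. Apply Lemma \ref{lem_regular} to $B_R(p)\subseteq N$ and to $B_{3R}(\tilde p)\subseteq X$. Regularity in $X$ is $A$-invariant. Each point of $B_R(p)$ has at least $\#A_p(2R)$ lifts in $B_{3R}(\tilde p)$, and $\vol B_{3R}(\tilde p)\le C(n)\#A_p(2R)\vol B_R(p)$. So for each $\eta$, the set of $(x,u)\in B_R(p)\times[0,U]$ such that $r_i^{1-u}$ fails to be $\eta$-regular at $x$ or at $\tilde x$ has relative measure tending to $0$. Let $\eta=\eta_i\to0$ slowly and use Markov's inequality.
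\end{proof}

From now on we fix a typical sequence and mostly drop the index $i$. We pass to subsequences freely, and $o(\cdot)$ refers to $i\to\infty$. Integrals of $\kappa$ and $\tilde\kappa$ are taken over regular values.

\begin{lem}\label{lem_slope}
For large $i$, the function $\kappa$ is nondecreasing on the regular values. Moreover, uniformly in $0\le u<u'\le U$,
\begin{align*}
D(x,r^{1-u})-D(x,r^{1-u'})&=\ell\int_u^{u'}(n-\kappa)+o(\ell),\\
\log\#A_x(r^{1-u})-\log\#A_x(r^{1-u'})&=\ell\int_u^{u'}(\tilde\kappa-\kappa)+o(\ell).
\end{align*}
\end{lem}

\begin{proof}
Given any sequence of regular pairs $u<u'$, apply Theorem \ref{thm_split}(2) at the scale $r^{1-u'}$ to the splitting map at scale $r^{1-u}$. In the limit, $\R^{\kappa(u')}$ splits off $\R^{\kappa(u)}$. This proves the first statement.

Limit measures on Euclidean spaces are multiples of Lebesgue measure. So for $\rho=r^{1-v}$ we have $D(x,e\rho)-D(x,\rho)=n-\kappa(v)+o(1)$, uniformly over regular $v$. For every $v$, this difference lies in $[0,n]$. Integrating with respect to $\log\rho$ gives the first formula. The same formula holds in $X$ with $\tilde\kappa$, and the second one then follows from \eqref{eq_count}.
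\end{proof}

\begin{lem}\label{lem_translation}
Let $u=u_i$ be regular and $\rho=r^{1-u}$. Suppose that, in the equivariant Gromov--Hausdorff sense \cite{FY},
$$(\rho^{-1}X,\tilde x,A)\overset{GH}\longrightarrow(\R^{\tilde\kappa},0,A_\infty),\qquad(\rho^{-1}N,x)\overset{GH}\longrightarrow(\R^\kappa,0).$$
Then $A_\infty$ is the group of translations by a linear subspace $V$ of codimension $\kappa$.
\end{lem}

\begin{proof}
The quotient map $\pi:\R^{\tilde\kappa}\to\R^{\tilde\kappa}/A_\infty=\R^\kappa$ is a submetry, so each coordinate axis lifts to a line through $0$. The corresponding coordinate of $\pi$ is $1$-Lipschitz and has slope $1$ along this line, so it is linear. Hence the orbits of $A_\infty$ are the cosets of $V=\ker\pi$. Thus $A_\infty$ acts on $V\times V^\perp$ transitively on the first factor and trivially on the second. As $A_\infty$ is abelian, each of its elements has constant displacement, and is therefore a translation.
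\end{proof}

\begin{prop}\label{prop_prog}
Let $\delta>0$ be fixed, and let $u=u_i$ and $u'=u+\delta$ be regular. Put $\rho=r^{1-u'}$. After passing to a subsequence, there are $\gamma_1,...,\gamma_j\in A_x(2\rho)$ with $j\le n$ such that the sets
$$\Pi(t)=A_x(\rho)+\{a_1\gamma_1+\cdots+a_j\gamma_j:\ a_\alpha\in\Z,\ |a_\alpha|\le t\}$$
satisfy
$$\log\#A_x(r^{1-u})-\log\#\Pi(r^\delta)\le\delta\,\big(\kappa(u')-\kappa(u)\big)\,\ell+o(\ell).$$
\end{prop}

Note that $\Pi(t)\subseteq A_x(3nt\rho)$ for $t\ge1$.

\begin{proof}
Let $V\subseteq\R^{\tilde\kappa(u')}$ be given by Lemma \ref{lem_translation} at the scale $\rho$. Choose an orthonormal basis $e_1,...,e_j$ of $V$, and choose $\gamma_\alpha\in A_x(2\rho)$ converging to the translation by $e_\alpha$. For an integer vector $a=\sum a_\alpha e_\alpha$ we write $\gamma(a)=\sum a_\alpha\gamma_\alpha$.

\textbf{Claim:} There is $c(n)>0$ such that for each fixed $\Lambda\ge3$ and all large $i$, the following holds. If $t\in[\ell,r^\delta]$ and $t\rho=r^{1-v}$ with $v$ regular, then
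$$\#\Pi(\Lambda t)\ge c(n)\,\Lambda^{\tilde\kappa(v)-\kappa(u')}\,\#\Pi(t).$$

It suffices to prove this along a subsequence of any given sequence of such $t=t_i$. Note that $t\to\infty$. Let $b$ be a splitting map at $\tilde x$ at scale $t\rho$. We use Theorem \ref{thm_split}(2) twice. At the scale $t\rho$, the map $b/(t\rho)$ converges to an isometry of $\R^{\tilde\kappa(v)}$. At the scale $\rho$, the map $b/\rho$ converges to a linear map $B:\R^{\tilde\kappa(u')}\to\R^{\tilde\kappa(v)}$ which is onto and is isometric on $(\ker B)^\perp$.

By Lemma \ref{lem_translation} at the scale $t\rho$, any sequence $\gamma\in A_x(3n\Lambda t\rho)$ subconverges to a translation. So the harmonic map $b\circ\gamma-b$ has oscillation $o(t\rho)$ on $B_{2t\rho}(\tilde x)$. By the Cheng--Yau gradient estimate \cite{CY}, its gradient is $o(1)$ on $B_{t\rho}(\tilde x)$, uniformly over such $\gamma$. Comparing its values at $\tilde x$ and $\gamma_\alpha\tilde x$, we get
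$$b\big((\gamma+\gamma_\alpha)\tilde x\big)-b(\gamma\tilde x)=b(\gamma_\alpha\tilde x)+o(\rho)=\rho Be_\alpha+o(\rho).$$
Adding at most $n\Lambda t$ of these identities, we find that
\begin{equation}\label{eq_linear}
b(\gamma(a)\tilde x)=\rho Ba+o(t\rho),\quad\text{uniformly for }\max_\alpha|a_\alpha|\le\Lambda t.
\end{equation}

The subspace $W=V\cap(\ker B)^\perp$ has dimension at least $\tilde\kappa(v)-\kappa(u')$. Its ball of radius $(\Lambda-2)t$ contains a $10nt$-separated set of at least $c(n)\Lambda^{\dim W}$ points. Round these points to nearest integer vectors $a\in V$. Since $B$ is isometric on $W$ and $b/(t\rho)$ converges to an isometry, \eqref{eq_linear} shows that the points $\gamma(a)\tilde x$ are $8nt\rho$-separated for large $i$. Hence the translates $\gamma(a)+\Pi(t)$ are disjoint subsets of $\Pi(\Lambda t)$. This proves the claim.

Let $\psi(\tau)=\log\#\Pi(e^\tau)$. It is nondecreasing, so
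$$\big(\psi(\delta\ell)-\psi(0)\big)\log\Lambda\ge\int_0^{\delta\ell-\log\Lambda}\big(\psi(\tau+\log\Lambda)-\psi(\tau)\big)\,d\tau.$$
The integrand is nonnegative, and the claim applies outside a set of measure $o(\ell)$. Also $\psi(0)\ge\log\#A_x(\rho)$. Letting $i\to\infty$ and then $\Lambda\to\infty$, we obtain
$$\log\#\Pi(r^\delta)-\log\#A_x(\rho)\ge\ell\int_u^{u'}\big(\tilde\kappa(v)-\kappa(u')\big)dv-o(\ell).$$
We subtract this from the second formula of Lemma \ref{lem_slope}. The result follows because $\kappa(v)\ge\kappa(u)$ for regular $v\ge u$.
\end{proof}

\section{The cubic dimension bound}\label{sec_proof}

We combine the three preceding sections to prove Theorem \ref{thm_higher}. Then we give the examples and deduce Theorem A.

\begin{proof}[Proof of Theorem \ref{thm_higher}]
Let $X=\widetilde M/\Gamma_{2m}$, and replace $\Gamma$ by the deck group $\Gamma/\Gamma_{2m}$ of $X$. This changes none of the ranks in the statement. Now $A=\Gamma_m$ is abelian and normal; let $N=X/A$ and fix $p\in N$. Put $E=n-d_1$. Since $m\ge2$ and $d_l(P)\le d_l$, the sum to be estimated is at most $E$ by \eqref{eq_milnor}. So we may assume that $E>0$ and $P>40$. Let $q=\lfloor P/10\rfloor$. As $q\ge3P/40$, it suffices to show that
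\begin{equation}\label{eq_goal}
\sum_l l\,d_l(P)\le\frac{3E}q.
\end{equation}
Here and below, $l$ runs from $m$ to $2m-P-1$.

\textbf{Step 1: the choice of points.} The deck group $\Gamma/A$ of $N$ maps onto $\Z^{d_1}$. So $\vol B_r(p)\ge cr^{d_1}$ for $r\ge1$, and $D(p,r)\le E\log r+C$. Define a function on $N$ by
$$F_r(x)=D(x,r^{1-q})+\frac1q\sum_{a\ge1,\ 4^a<q}2^{a+1}D\big(x,r^{1-4^a/2}\big).$$
By Theorem \ref{thm_collapse},
$$\int F_r\,d\mu_{r^2}\le\Big(\frac14+\sum_{a\ge1}2^{-a}\Big)\frac{E\log r}q+C=\frac{5E\log r}{4q}+C.$$
Since $F_r\ge0$, the set $\{F_r\le2q^{-1}E\log r\}$ has $\mu_{r^2}$-measure at least $1/3$ for large $r$. By \eqref{eq_gauss}, there is $L=L(n)\ge2$ such that this set fills at least a fraction $c(n)>0$ of $B_{Lr}(p)$.

Take $r=r_i\to\infty$, $\ell=\log r$, and $U=q+1$. By Proposition \ref{prop_conj} and Corollary \ref{cor_typical}, there are an integer $K$ and a typical sequence $x=x_i\in B_{Lr}(p)$ such that
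\begin{equation}\label{eq_F}
F_r(x)\le\frac{2E\ell}q
\end{equation}
and
\begin{equation}\label{eq_K}
|K\Ad_g\gamma|_x\le K^2|\gamma|_x\quad\text{for all }\gamma\in A\text{ and all }g\in\Gamma\text{ with }d(p,gp)\le r.
\end{equation}
Constants $C$ below may depend on anything except $i$.

\textbf{Step 2: the choice of scales.} Let $0=u_0<u_1<\cdots<u_J=q$ consist of the points of $[0,q]$ that are multiples of $1/2$, together with those that, for some $a\ge0$, are multiples of $8^a/q$ not exceeding $4^{a+1}$. Then
$$J\le2q+\sum_{a\ge0}4q\cdot2^{-a}=10q\le P,$$
and the gaps $\delta_j=u_{j+1}-u_j$ satisfy
\begin{equation}\label{eq_gaps}
\delta_j\le\tfrac12\ \text{ for all }j,\qquad\delta_j\le8^a/q\ \text{ if }u_{j+1}\le4^{a+1}.
\end{equation}
Since $x_i$ is typical, there are $\tau=\tau_i\ge0$ with $\tau_i\to0$ such that all $u_j+\tau$ are regular. We put
$$\rho_j=r^{1-u_j-\tau},\qquad\kappa_j=\kappa(u_j+\tau),$$
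and pass to a subsequence along which the $\kappa_j$ are constant.

\textbf{Claim 1:} $\kappa_0\ge d_1$.

Write $d=d_1$ and let $\pi:\Gamma/A\to\Z^d$ be onto. For fixed $g$, the points $g^ax$ with $0\le a\le r$ lie in $B_{Cr}(p)$. This ball is covered by $r^{o(1)}$ balls of radius $\rho_0$. So for large $i$, some positive power of $g$ moves $x$ by at most $2\rho_0$. Hence the finite set
$$\Sigma=\{\pi(g):d(x,gx)\le2\rho_0\}$$
spans $\R^d$. Choose $g_1,...,g_d$ with $d(x,g_\alpha x)\le2\rho_0$ so that $|\det(\pi(g_1),...,\pi(g_d))|$ is maximal. In the basis $\{\pi(g_\alpha)\}$, all elements of $\Sigma$ have coordinates in $[-1,1]$. It follows that for any integer $\Lambda\ge 1$, the $\Lambda^d$ points $g_1^{2a_1}\cdots g_d^{2a_d}x$ with $0\le a_\alpha<\Lambda$ are $2\rho_0$-separated. They lie within $4d\Lambda\rho_0$ of $x$. In the limit, a ball of radius $4d\Lambda$ in $\R^{\kappa_0}$ contains $\Lambda^d$ points that are $2$-separated. Letting $\Lambda\to\infty$ proves Claim 1.

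\textbf{Claim 2:} We have
$$\ell\sum_{j=0}^{J-1}\delta_j(\kappa_{j+1}-\kappa_j)+D(x,r^{1-q})\le\frac{3E\ell}q+o(\ell).$$

The terms of the sum are nonnegative by Lemma \ref{lem_slope}. We group the intervals $[u_j,u_{j+1}]$ according to which of the blocks $[0,4]$, $[4,16]$, $[16,64],...$ contains them. By \eqref{eq_gaps} and Claim 1, the first block contributes at most $(n-\kappa_0)\ell/q\le E\ell/q$. The block starting at $4^a<q$, where $a\ge1$, contributes at most $8^aq^{-1}(n-\kappa(4^a+\tau))\ell$. By Lemma \ref{lem_slope} on $[4^a/2,4^a]$ and $D\ge0$,
$$\frac{4^a}2\big(n-\kappa(4^a+\tau)\big)\ell\le D\big(x,r^{1-4^a/2}\big)+o(\ell).$$
So the left side of Claim 2 is at most $E\ell/q+F_r(x)+o(\ell)$, and Claim 2 follows from \eqref{eq_F}.

\textbf{Step 3: one commutator for each change of scale.} For each $l$, choose a composition $\ad_{g_{l,P-1}}\circ\cdots\circ\ad_{g_{l,0}}$ of rank $d_l(P)$, and a subgroup $Z_{l,0}\cong\Z^{d_l(P)}$ of $\Gamma_l/\Gamma_{l+1}$ on which it is injective. Put
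$$Z_{l,j+1}=\ad_{g_{l,j}}(Z_{l,j})\subseteq\Gamma_{l+j+1}/\Gamma_{l+j+2}.$$
Each map $\ad_{g_{l,j}}:Z_{l,j}\to Z_{l,j+1}$ is an isomorphism of free abelian groups. For $\Sigma\subseteq A$, let $\gr_{l,j}\Sigma$ be the set of elements of $Z_{l,j}$ that have a representative in $\Sigma\cap\Gamma_{l+j}$, and let
$$c_{l,j}(\rho)=\log\#\gr_{l,j}A_x(\rho).$$
For fixed $j$, the groups $Z_{l,j}$ lie in different layers. So they are among the successive quotients of a single filtration of $A$, of length at most $2m$, and Lemma \ref{lem_graded} applies to them.

\textbf{Claim 3:} For $0\le j<J$,
$$\sum_lc_{l,j}(\rho_j)\le\sum_lc_{l,j+1}(\rho_{j+1})+\delta_j(\kappa_{j+1}-\kappa_j)\,\ell+o(\ell).$$

Apply Proposition \ref{prop_prog} with $u=u_j+\tau$ and $\delta=\delta_j$. We obtain elements $\gamma_\alpha\in A_x(2\rho_{j+1})$ and a set $\Pi=\Pi(r^{\delta_j})\subseteq A_x(3n\rho_j)$. By Lemma \ref{lem_graded}(3),
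$$\sum_lc_{l,j}(\rho_j)\le\sum_l\log\#\gr_{l,j}(\Pi-\Pi)+\delta_j(\kappa_{j+1}-\kappa_j)\,\ell+o(\ell).$$
In view of Lemma \ref{lem_graded}(2), it remains to show that $\gr_{l,j}(\Pi-\Pi)$ injects into $\gr_{l,j+1}A_x(C\rho_{j+1})$.

For $g\in\Gamma$, the endomorphism $\Ad_g-1$ of $A$ maps each term of the lower central series contained in $A$ into the next one. So $(\Ad_g-1)^m=0$. Define an endomorphism of $A$ by
$$\Log_g=\sum_{\nu=1}^m(-1)^{\nu+1}\frac{m!}\nu(\Ad_g-1)^\nu.$$
Then $\Log_{g^a}=a\Log_g$ for all $a\in\Z$. Indeed, this is an identity in the torsion-free ring $\Z[z]/((z-1)^m)$, and it holds over $\mathbb Q$.

Let $g=g_{l,j}$ and $\Theta=K\Log_g$. For $\gamma\in A$, the element $\Theta(a\gamma)=K\Log_{g^a}\gamma$ is an integer combination of the elements $K\Ad_{g^{a\nu}}\gamma$, $0\le\nu\le m$, with coefficients depending only on $m$. If $|a|\le2\sqrt r$ and $i$ is large, then $d(p,g^{a\nu}p)\le r$. So \eqref{eq_K} gives
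\begin{equation}\label{eq_contract}
|\Theta(a\gamma)|_x\le C|\gamma|_x\qquad\text{for all }\gamma\in A\text{ and }|a|\le2\sqrt r.
\end{equation}
Every element of $\Pi-\Pi$ is the sum of an element of $A_x(2\rho_{j+1})$ and at most $n$ terms $a_\alpha\gamma_\alpha$ with $|a_\alpha|\le2r^{\delta_j}\le2\sqrt r$. By \eqref{eq_contract},
$$\Theta(\Pi-\Pi)\subseteq A_x(C\rho_{j+1}).$$
Finally, $\Theta$ maps $\Gamma_{l+j}$ into $\Gamma_{l+j+1}$ and induces the map $K\,m!\,\ad_g:Z_{l,j}\to Z_{l,j+1}$, which is injective. This proves Claim 3.

\textbf{Step 4: the two ends.} Since $x\in B_{Lr}(p)$, an element $\gamma\in A$ of word length $O(r)$ in $\Gamma$ has $|\gamma|_x\le Cr$. Applying Lemma \ref{lem_distortion} to a basis of $Z_{l,0}$, we get $c_{l,0}(Cr)\ge l\,d_l(P)\,\ell$. As $\rho_0=r^{1-o(1)}$, Lemma \ref{lem_graded}(2) gives
$$c_{l,0}(\rho_0)\ge l\,d_l(P)\,\ell-o(\ell).$$
At the other end, Lemma \ref{lem_graded}(1) and \eqref{eq_count} give
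$$\sum_lc_{l,J}(\rho_J)\le\log\#A_x(\rho_J)+C\le D(x,r^{1-q})+C.$$
We sum Claim 3 over $j$ and use Claim 2:
$$\ell\sum_l l\,d_l(P)\le\frac{3E\ell}q+o(\ell).$$
Dividing by $\ell$ and letting $i\to\infty$ proves \eqref{eq_goal}.
\end{proof}

The following is Wei's construction \cite{Wei}. We include the computation because we need the dimension.

\begin{prop}\label{prop_example}
Every nontrivial finitely generated torsion-free nilpotent group $\Gamma$ of rank $k$ is the fundamental group of an open manifold with $\Ric>0$ of dimension at most $k+16\sum_ll^2d_l$.
\end{prop}

\begin{proof}
By Malcev's theorem, $\Gamma$ is a lattice in a simply connected nilpotent Lie group $G$ of dimension $k$. Write its Lie algebra as $\bigoplus V_l$, where $\bigoplus_{j\ge l}V_j$ is the $l$-th term of the lower central series. Then $\dim V_l=d_l$. Fix an inner product making the $V_l$ orthogonal. Put
$$\beta_l=2l-1,\qquad\beta=\sum\beta_ld_l,\qquad q=4\sum\beta_l(\beta_l+1)d_l,$$
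and, for a small $\varepsilon>0$,
$$f(r)=r(1+r^2)^{-1/4},\qquad h_l(r)=\big(\varepsilon(1+r^2)^{-1/2}\big)^{\beta_l}.$$
Let $g_r$ be the left-invariant metric on $G$ obtained by multiplying lengths in $V_l$ by $h_l(r)$. Then $dr^2+f^2ds_q^2+g_r$, where $ds_q^2$ is the round metric on $S^q$, is a smooth complete metric on $\R^{q+1}\times(\Gamma\backslash G)$.

We have $0<f'\le1$, $h_l'\le 0$, and
$$-\frac{f''}f=\frac{6+r^2}{4(1+r^2)^2}>\frac1{4(1+r^2)},\qquad\frac{h_l''}{h_l}\le\frac{\beta_l(\beta_l+1)}{1+r^2}.$$
So the Ricci curvatures in the radial and spherical directions, namely
$$-q\frac{f''}f-\sum d_l\frac{h_l''}{h_l}\qquad\text{and}\qquad-\frac{f''}f+(q-1)\frac{1-f'^2}{f^2}-\frac{f'}f\sum d_l\frac{h_l'}{h_l},$$
are positive. On $TG$, the Ricci tensor is the sum of $\Ric(g_r)$ and a tensor with eigenspaces $V_l$ and eigenvalues
$$\beta_l\,\frac{(1-r^2)+q(1+r^2/2)-\beta r^2}{(1+r^2)^2}\ge\frac1{1+r^2}.$$
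For $l\ge a+b$ we have $h_l/(h_ah_b)\le\varepsilon(1+r^2)^{-1/2}$. This bounds the structure constants in a $g_r$-orthonormal frame, so $|\Ric(g_r)|\le C\varepsilon^2/(1+r^2)$. By the Codazzi equation, the mixed term $\Ric(\partial_r,\xi)$ for left-invariant $\xi$ equals, up to sign, the trace of $\ad_\xi$ composed with the shape operator. It vanishes, because the shape operator is scalar on each $V_l$ while $\ad_\xi$ raises $l$. The other mixed terms vanish by symmetry. Hence $\Ric>0$ for small $\varepsilon$. The dimension is $k+q+1\le k+16\sum l^2d_l$.
\end{proof}

\begin{proof}[Proof of Theorem A]
We first show that any finitely generated $\Gamma\subseteq\pi_1(M)$ with $d_s\ge1$, where $s\ge2$, satisfies
\begin{equation}\label{eq_cubic}
s^3\le1280\,(n-d_1).
\end{equation}
For $s\le6$ this follows from \eqref{eq_milnor}. Let $s\ge7$, $m=\lfloor(s+1)/2\rfloor\ge4$, and $P=\lfloor m/2\rfloor$. Some commutator $[g_1,[g_2,...,[g_{s-1},g_s]...]]$ has infinite order in $\Gamma_s/\Gamma_{s+1}$. Its inner commutators then have infinite order in their layers, so $d_l(P)\ge1$ whenever $l+P\le s$. Since $2m-1\le s$, Theorem \ref{thm_higher} gives
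$$40(n-d_1)\ge P(m-P)\frac{3m-P-1}2\ge\frac{(m^2-1)(5m-2)}{16}\ge\frac{m^3}4\ge\frac{s^3}{32}.$$
This proves \eqref{eq_cubic}.

If $\Gamma$ is torsion-free nilpotent of rank $k$ and step $s$, then $d_s\ge1$. By \eqref{eq_milnor} we have $n-d_1\ge2(k-d_1)$, and therefore
$$n-k\ge\frac{n-d_1}2\ge\frac{s^3}{2560}.$$

For the converse, let $\Gamma=\Z^s\rtimes\Z$, where the generator of $\Z$ acts by a unipotent Jordan block. It has rank $s+1$ and step $s$, with $d_1=2$ and $d_2=\cdots=d_s=1$. For $s\ge2$ we have $16\sum l^2d_l\le12s^3$. We apply Proposition \ref{prop_example} and multiply by a flat torus of dimension $k-s-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
(1) By \cite[Corollary 4]{KW}, $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$. If its quotient by torsion has step $s\ge2$, then some $s$-fold commutator has infinite order. The entries of this commutator generate a nilpotent group $\Gamma$ with $\Gamma_s$ infinite, so that $d_s\ge1$. By \eqref{eq_cubic}, $s\le(1280n)^{1/3}\le11n^{1/3}$.

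(2) For $\mathrm{UT}(\nu,\Z)$, the $l$-th layer is the $l$-th superdiagonal, so $d_l=\nu-l$. Proposition \ref{prop_example} gives a manifold of dimension at most $C\nu^4$. If $g$ is the unipotent Jordan block, then $\ad_g$ maps each layer onto the next one, so $d_l(P)=\nu-l-P$ for $l+P\le\nu$. Theorem \ref{thm_higher} with $m=\lfloor\nu/4\rfloor$ and $P=\lfloor m/2\rfloor$ gives $n\ge c\nu^4$ for large $\nu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} M. T. Anderson, \textit{On the topology of complete manifolds of nonnegative Ricci curvature}, Topology 29 (1990), 41--55.

\bibitem{BGL} D. Bakry, I. Gentil, and M. Ledoux, \textit{Analysis and geometry of Markov diffusion operators}, Grundlehren Math. Wiss. 348, Springer, 2014.

\bibitem{Bass} H. Bass, \textit{The degree of polynomial growth of finitely generated nilpotent groups}, Proc. London Math. Soc. 25 (1972), 603--614.

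\bibitem{BNS} E. Bru\`e, A. Naber, and D. Semola, \textit{Fundamental groups and the Milnor conjecture}, Ann. of Math. 201 (2025), 225--289.

\bibitem{CC1} J. Cheeger and T. H. Colding, \textit{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996), 189--237.

\bibitem{CC2} J. Cheeger and T. H. Colding, \textit{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997), 406--480.

\bibitem{CG_split} J. Cheeger and D. Gromoll, \textit{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971), 119--128.

\bibitem{CG_soul} J. Cheeger and D. Gromoll, \textit{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972), 413--443.

\bibitem{CY} S. Y. Cheng and S.-T. Yau, \textit{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975), 333--354.

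\bibitem{CK} B. Chow and R. Koirala, \textit{The Fisher metric of the Ricci flow heat kernel}, arXiv:2608.14478.

\bibitem{CN} T. H. Colding and A. Naber, \textit{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012), 1173--1229.

\bibitem{FY} K. Fukaya and T. Yamaguchi, \textit{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992), 253--333.

\bibitem{Ge} J. Ge, \textit{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.

\bibitem{Gro} M. Gromov, \textit{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--73.

\bibitem{Gui} Y. Guivarc'h, \textit{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem{Hoch} M. Hochman, \textit{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.

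\bibitem{KL} V. Kapovitch and N. Li, \textit{On dimensions of tangent cones in limit spaces with lower Ricci curvature bounds}, J. Reine Angew. Math. 742 (2018), 263--280.

\bibitem{KW} V. Kapovitch and B. Wilking, \textit{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{LY} P. Li and S.-T. Yau, \textit{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986), 153--201.

\bibitem{Mil} J. Milnor, \textit{A note on curvature and fundamental group}, J. Differential Geom. 2 (1968), 1--7.

\bibitem{NPZ} D. Navarro, J. Pan, and X. Zhu, \textit{Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12}, arXiv:2606.27724.

\bibitem{Ni} L. Ni, \textit{The entropy formula for linear heat equation}, J. Geom. Anal. 14 (2004), 87--100; addenda, 369--374.

\bibitem{Pan_escape} J. Pan, \textit{On the escape rate of geodesic loops in an open manifold with nonnegative Ricci curvature}, Geom. Topol. 25 (2021), 1059--1085.

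\bibitem{Pan_gap} J. Pan, \textit{Nonnegative Ricci curvature and escape rate gap}, J. Reine Angew. Math. 782 (2022), 175--196.

\bibitem{Pan_nil} J. Pan, \textit{Nonnegative Ricci curvature, nilpotency, and Hausdorff dimension}, arXiv:2309.01147.

\bibitem{Per} G. Perelman, \textit{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Wei} G. Wei, \textit{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. 19 (1988), 311--313.

\bibitem{Wilk} B. Wilking, \textit{On fundamental groups of manifolds of nonnegative curvature}, Differential Geom. Appl. 13 (2000), 129--165.

\end{thebibliography}

\end{document}
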